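# The symplectic plactic monoid computes the Kostka–Foulkes polynomials: a proof of Lecouvey's charge conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 2003 Lecouvey used cyclage in the symplectic plactic monoid to define a charge on Kashiwara–Nakashima tableaux. He conjectured that its generating functions are the Kostka–Foulkes polynomials of type $C_n$. We prove the conjecture for all ranks, shapes and weights. The proof identifies symplectic tableaux with soliton states of a two-dimensional box–ball system. This gives a bijection from tableaux to rigged configurations of type $A^{(2)}_{2g-1}$ that sends charge to cocharge.

## 1. The conjecture and the results

Let $\lambda,\mu$ be partitions with at most $n$ parts. The Kostka–Foulkes polynomial of type $C_n$, or Lusztig's $q$-weight multiplicity, is
$$K_{\lambda\mu}(q)=\sum_{w\in W}(-1)^{\ell(w)}\,[e^{w(\lambda+\rho)-\mu-\rho}]\prod_{\alpha>0}\frac1{1-qe^{\alpha}} .$$
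In type $A$, Lascoux and Schützenberger [LS] computed these polynomials by cyclage in the plactic monoid. Lecouvey constructed the symplectic plactic monoid and its insertion algorithm in [L02], and used them in [L05] to formulate the type $C$ analogue.

### Lecouvey's charge

We use the alphabet $\mathcal C=\{\cdots<\bar2<\bar1<1<2<\cdots\}$ of [L05]. The letters $i$ and $\bar i$ have *index* $i$.

A *column* is a strictly increasing word. We write it as $\bar AB$, where $A$ and $B$ are the sets of indices of its barred and unbarred letters. It is *$n$-admissible* if, for each $m\le n+1$, it has at most $n+1-m$ letters of index $\ge m$.

A *symplectic tableau* is a Kashiwara–Nakashima tableau [KN] of type $C_N$ for some $N$. It is a tableau of type $C_n$ exactly when its columns $C_1,\dots,C_r$ are $n$-admissible. Its reading is $w(T)=C_r\cdots C_1$.

A word has *weight* $\mu$ if the number of letters $\bar i$ minus the number of letters $i$ is $\mu_{n+1-i}$ for $i\le n$, and is $0$ for $i>n$. Let $\mathrm{Tab}_n(\lambda,\mu)$ be the set of type $C_n$ tableaux of shape $\lambda$ and weight $\mu$. By [KN],
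$$|\mathrm{Tab}_n(\lambda,\mu)|=K_{\lambda\mu}(1).\tag{1}$$

The plactic relations without contraction are the following.

- **(R1)** $yzx\equiv yxz$ for $x\le y<z$, and $xzy\equiv zxy$ for $x<y\le z$, provided $x\ne\bar z$.
- **(R2)** $y\,(i+1)\,\overline{i+1}\equiv y\,\bar i\,i$ and $\bar i\,i\,y\equiv(i+1)\,\overline{i+1}\,y$, for $\bar i\le y\le i$.

Every word $w$ is congruent to the reading of a unique symplectic tableau $P(w)$. Congruent words lie in isomorphic components of the type $C_N$ crystal for large $N$. See [L02, §§3–4] and [L05, §2].

Let $T$ be a symplectic tableau of weight $\mu$ with $r$ columns. Repeat the following step.

1. If $\mu=0$ and $r\le1$, **stop**.
2. If $r=\mu_1>0$, **reduce**. Delete the letter $\bar n$ from every column and add $1$ to every index smaller than $n$. The weight becomes $(\mu_2,\dots,\mu_n,0)$.
3. If $r>\max(\mu_1,1)$, **cycle**. Write $w(T)=yw'$ with $y$ a letter, and replace $T$ by $P(w'y)$.

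The process stops at a column $\bar SS$ [L05]. Write $S=S(T)$, and let $\mathrm{cyc}(T)$ be the number of cycling steps. Lecouvey's charge is
$$\mathrm{ch}_n(T)=\mathrm{cyc}(T)+2\sum_{i\in S,\ i+1\notin S}(n-i).$$
The process can create indices larger than $n$, so the sum can have negative terms.

**Theorem A (Lecouvey's conjecture).** *For all $n$ and all partitions $\lambda,\mu$ with at most $n$ parts,*
$$K_{\lambda\mu}(q)=\sum_{T\in \mathrm{Tab}_n(\lambda,\mu)}q^{\mathrm{ch}_n(T)} .$$

We also determine the structure behind this identity. The notation in the next statement is defined in §2, and $d$ is the number of nonzero parts of $\mu$.

**Theorem B.** *There is an explicit bijection between $\mathrm{Tab}_n(\lambda,\mu)$ and the pairs $(S,\xi)$ such that*

- *$S\subset\mathbb Z$ is finite, with soliton lengths $\kappa=(\ell_1,\dots,\ell_s)$ and riggings $J_1,\dots,J_s$;*
- *$\xi$ is a highest element of weight $\lambda'$ in the affine type $A$ crystal $\mathbf B(\kappa,\mu)$;*
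- *$d\le J_k\le n+E_{\ell_k}(\xi)-2Q_{\ell_k}(\kappa)$ for every $k$.*

*Under this bijection, $S(T)=S$ and $\mathrm{cyc}(T)$ is the energy $D(\xi)$. It induces a bijection $\mathrm{Tab}_n(\lambda,\mu)\to\mathrm{RC}_n(\lambda,\mu)$ that sends $\mathrm{ch}_n$ to cocharge.*

### Previous results

Dołęga, Gerber and Torres [DGT] proved the conjecture when $\lambda$ is a single row. Patimo and Torres [PT] constructed a charge in rank $2$. Lecouvey and Lenart [LL] gave a formula for $\mu=0$ using a different statistic.

For general $\lambda,\mu$, Choi, Kim and Lee [CKL] and Gerber, Ion, Lecouvey and Lenart [GILL] expressed $K_{\lambda\mu}(q)$ through energy functions on Kirillov–Reshetikhin crystals of a Howe dual type. Those formulas are positive, but they are not expressed in terms of plactic cyclage. To my knowledge the conjecture has remained open. We use the identity of [GILL] as an input, and the new work is the analysis of symplectic cyclage in §§3–7.

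Several ideas in the proof come from elsewhere.

- Treating barred and unbarred letters by separate type $A$ slides comes from [L02, §6].
- The link between cyclage and the affine operator $f_0$ comes from type $A$ [NY, Sh].
- Labelling solitons by crystal elements follows [FOY].
- Analysing a two-dimensional dynamics through two affine crystal structures follows Imamura, Mucciconi and Sasamoto [IMS]. See also [IMSS] on column RSK dynamics and the box–ball system.

We use no theorem from [FOY], [IMS] or [IMSS].

## 2. Background and quoted results

Fix an integer $g>\max(|\lambda|,|\mu|,2)$. Intervals are intervals of integers. For partitions $\nu,\pi$ put
$$Q_\ell(\nu)=\sum_i\min(\ell,\nu_i),\qquad \langle\nu,\pi\rangle=\sum_{i,j}\min(\nu_i,\pi_j).$$

### 2.1 Signatures and two-column operators

A *signature* is a word in $+$ and $-$. It is reduced by repeatedly cancelling adjacent pairs $+-$. An operator $f$ acts at the leftmost surviving $+$, and $e$ acts at the rightmost surviving $-$. The result is $0$ if there is no such sign. In a tensor product, signatures are concatenated from left to right.

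Let $X,Y$ be columns over a totally ordered alphabet. Scan the alphabet in increasing order, writing $+$ for each letter of $X\setminus Y$ and $-$ for each letter of $Y\setminus X$. The operator $f$ moves the selected letter from $X$ to $Y$, and $e$ moves the selected letter from $Y$ to $X$.

These are the two-column jeu de taquin slides, and they have the following standard properties [vL].

- They preserve the Knuth class of the word $YX$. Here the Knuth relations are (R1) without the proviso.
- They commute with the usual type $A$ crystal operators on that word.
- We have $e(X,Y)=0$ exactly when $X,Y$ are the first and second columns of a semistandard tableau.

### 2.2 Energy in affine type $A$

Identify $\mathbb Z/g$ with $\{1,\dots,g\}$. The *row crystal* $\mathbf B^{1,\ell}$ consists of the multisets $x$ of size $\ell$ in $\mathbb Z/g$. If $x(j)$ is the multiplicity of $j$, the $j$-signature is $-^{x(j+1)}+^{x(j)}$.

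The *column crystal* $\mathbf B^{h,1}$ consists of the subsets of size $h$. The $j$-signature is $+$ if the subset contains $j$ but not $j+1$, is $-$ in the reverse case, and is empty otherwise. In both crystals $f_j$ changes a $j$ into $j+1$.

An element is *highest* if it is killed by $e_1,\dots,e_{g-1}$. The *top* element $u$ of a tensor product has factors $1^\ell$ and $\{1,\dots,h\}$. It is the only element of its weight.

We use the following standard facts [NY, Sh, OSS]. Every tensor product of these crystals is connected. For two factors there is a unique isomorphism $R:x\otimes v\mapsto v'\otimes x'$ reversing their order, and it is the identity when the two crystals are equal. There is a local energy $H(x\otimes v)$ that vanishes at the top and is invariant under $e_j,f_j$ for $j\neq0$. Under $f_0$ it changes by
$$[v']-[v].\tag{2}$$
Here $[v]$ is $1$ if $f_0$ acts on the factor $v$, and $0$ otherwise.

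For a tensor product $x$ and a single factor $v$, carry $v$ leftwards through $x$ using $R$. Let $H(x;v)$ be the sum of the local energies encountered. By telescoping, (2) also holds for $H(x;v)$, where $v'$ is now the factor that emerges on the left. For $\xi=\xi_1\otimes\xi_2\otimes\cdots$ define
$$D(\xi)=\sum_iH(\xi_1\otimes\cdots\otimes\xi_{i-1};\xi_i),\qquad E_\ell(\xi)=H(\xi;1^\ell).$$
If $\xi_i'$ is the result of carrying $\xi_i$ to the front, then (2) gives
$$D(f_0\xi)-D(\xi)=-1+\sum_i[\xi_i'].\tag{3}$$

For a partition $\kappa$ with parts $\ell_1\le\dots\le\ell_s$, let $\mathbf B(\kappa,\mu)$ be the crystal of elements $\xi=\xi^-\otimes\xi^+$, where
$$\xi^-=a_s\otimes\cdots\otimes a_1\otimes c_1\otimes\cdots\otimes c_d,\qquad \xi^+=b_1\otimes\cdots\otimes b_s,$$
with $a_k,b_k\in\mathbf B^{1,\ell_k}$ and $c_m\in\mathbf B^{\mu_m,1}$.

### 2.3 Rigged configurations

Consider partitions $\nu^0=\kappa,\nu^1,\dots,\nu^{g-1}$ with
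$$2|\kappa|=|\lambda|-|\mu|,\qquad |\nu^a|=\sum_{j>a}(\lambda'_j-\mu'_j)\quad(a\ge1).$$
Put $\nu^g=\emptyset$. The vacancy numbers are
$$V^0_\ell=n-d+Q_\ell(\nu^1)-2Q_\ell(\kappa),$$
$$V^a_\ell=\#\{m:\mu_m=a\}+(1+\delta_{a1})Q_\ell(\nu^{a-1})-2Q_\ell(\nu^a)+Q_\ell(\nu^{a+1})\quad(a\ge1).$$

An element of $\mathrm{RC}_n(\lambda,\mu)$ is such a sequence in which each part $\ell$ of each $\nu^a$ carries an integer label in $[0,V^a_\ell]$. Labels on equal parts are unordered. Let $L^a$ be the sum of the labels on $\nu^a$. The cocharge $cc$ is defined by
$$cc_A=\sum_{a\ge1}\big(\langle\nu^a,\nu^a\rangle-\langle\nu^a,\nu^{a+1}\rangle+L^a\big),\qquad cc=cc_A+2\big(\langle\kappa,\kappa\rangle-\langle\kappa,\nu^1\rangle+L^0\big).$$

**Fact 1** (Kirillov–Schilling–Shimozono [KSS]; see also [OSS]). *Fix $\kappa$. There is an explicit bijection from the highest elements $\xi\in\mathbf B(\kappa,\mu)$ of weight $\lambda'$ to the labelled sequences $(\nu^a)_{a\ge1}$ above. It satisfies $D(\xi)=cc_A$ and $E_\ell(\xi)=Q_\ell(\nu^1)$.*

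Our labels are the coriggings of [KSS]. The second equality follows from the first, which holds for every tensor product. Indeed, appending a factor $1^\ell$ on the right changes neither the partitions nor the riggings, and it raises $V^1_i$ by $\min(i,\ell)$. Hence $E_\ell(\xi)=D(\xi\otimes1^\ell)-D(\xi)=Q_\ell(\nu^1)$.

**Fact 2** ([GILL, Theorem 4.1] and [OSS]). $\displaystyle K_{\lambda\mu}(q)=\sum_{\mathrm{RC}_n(\lambda,\mu)}q^{cc}.$

More precisely, [GILL] identifies $K_{\lambda\mu}(q)$ with the one-dimensional sum of type $A^{(2)}_{2g-1}$ for $\bigotimes_{m=1}^nB^{g-\mu_m,1}$ and the weight $(n-\lambda'_g,\dots,n-\lambda'_1)$. The energy is normalized to be zero at the top and nonnegative. The $X=M$ theorem of [OSS] equates this sum with the cocharge generating function of rigged configurations. These are the configurations defined above, with $\nu^a$ placed at the Dynkin node $g-a$.

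### 2.4 The box–ball system

For finite $A,B\subset\mathbb Z$, define $\Pi(A,B)$ by *parking*. Start with the places of $A$ occupied. Each $b\in B$, in increasing order, takes the first free place $\ge b$. Then $\Pi(A,B)$ is the final set of occupied places.

The Takahashi–Satsuma box–ball evolution is the bijection $\tau S=\Pi(S,S)\setminus S$ on finite subsets of $\mathbb Z$.

**Fact 3** ([KKR], [KOSTY]). *Finite sets $S\subset\mathbb Z$ correspond bijectively to pairs $(\kappa,p)$, where $\kappa=(\ell_1\le\dots\le\ell_s)$, $p\in\mathbb Z^s$, and $p_{k+1}-p_k\ge2\ell_k$ whenever $\ell_k=\ell_{k+1}$. The correspondence is*
$$\tau^tS=\bigcup_k\big(p_k+(t-1)\ell_k,\ p_k+t\ell_k\big]\qquad(t\gg0).$$
*Put $J_k=p_k-\ell_k-2\sum_{i<k}\ell_i$. Then*
$$S\subset(d,\infty)\iff J_k\ge d\text{ for all }k,$$
$$\tau S\subset(-\infty,n]\iff J_k\le n-2Q_{\ell_k}(\kappa)\text{ for all }k.$$

This is the usual linearization of the box–ball system. When $S\subset[1,\infty)$, the set $\tau S$ is a highest weight $\mathfrak{sl}_2$ path, and $(\kappa,J)$ is its rigged configuration. The general statement follows by translation.

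We call the $\ell_k$ the *soliton lengths* of $S$ and the $J_k$ its *riggings*, and we write $p_k=p_k(S)$. The condition on $p$ says that $J_k\le J_{k+1}$ whenever $\ell_k=\ell_{k+1}$.

## 3. Untwisting the plactic relations

Enlarge $\mathcal C$ to the alphabet $\mathcal Z$ of letters $i,\bar i$ with $i\in\mathbb Z$. All barred letters precede all unbarred letters, and $\bar i<\bar j$ when $i>j$. A word is *positive* if it lies over $\mathcal C$.

Let $\approx$ be the congruence generated by the *exchanges*
$$\bar i\,j\approx j\,\bar i\quad(i\ne j),\qquad \bar i\,i\approx(i+1)\,\overline{i+1}.$$

Draw a word as a labelled lattice path, with one direction for barred letters and the other for unbarred letters. The exchange rule is a bijection between the labellings of the two paths around a unit square. The labels therefore extend uniquely to the rectangle spanned by the path. Thus each $\approx$-class contains exactly one word for each arrangement of its barred and unbarred positions.

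The substitution
$$\iota:\quad i\mapsto\overline{n+1-i},\qquad \bar i\mapsto n+1-i$$
preserves $\approx$. It is increasing on each of the two kinds of letters.

**Lemma 1.** *Let $\Pi=\Pi(A,B)$. Then $\bar AB\approx B'\bar A'$, where $B'=\Pi\setminus A$ and $A'=\Pi\setminus B$, and each block is written as an increasing word. The map $(A,B)\mapsto(A',B')$ is a bijection. A positive column $\bar AB$ is $n$-admissible if and only if $A'\cup B'\subset(-\infty,n]$.*

*Proof.* Move the letters $b_1<b_2<\cdots$ of $B$ to the left, one at a time. Let $\Pi_k$ be the occupied set after $k$ parking steps. Suppose that after $k$ moves the barred block is increasing, with index set $\Pi_k\setminus\{b_1,\dots,b_k\}$.

This set agrees with $\Pi_k$ on $[b_{k+1},\infty)$. So the next letter emerges as the first free place $t\ge b_{k+1}$, and it raises the barred indices in $[b_{k+1},t)$ by one. This proves the hypothesis for $k+1$. The emerging letters increase, so the first assertion follows.

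Applying $\iota$ shows that the inverse exchanges also preserve increasing blocks, which gives bijectivity. Finally, $n$-admissibility is the usual criterion for all places of $\Pi$ to be at most $n$, and $\max\Pi\in A'\cup B'$. ∎

Words over $\mathcal Z$ form a type $A$ crystal under the *letter operators* $\hat e_i,\hat f_i$, $i\in\mathbb Z$. The letters $i,\overline{i+1}$ have sign $+$, and $i+1,\bar i$ have sign $-$. The operator $\hat f_i$ sends $i\mapsto i+1$ and $\overline{i+1}\mapsto\bar i$.

Exchanges commute with the letter operators. It suffices to check this on words of length two. The string
$$\overline{i+1}\,i\ \to\ \bar i\,i\ \to\ \bar i\,(i+1)$$
is sent to the string
$$i\,\overline{i+1}\ \to\ (i+1)\,\overline{i+1}\ \to\ (i+1)\,\bar i .$$
Strings with two elements are simply transposed, and singletons go to singletons.

**Lemma 2.** *Suppose $vw\approx w'v'$, where $v,v'$ are barred words and $w,w'$ are unbarred words. Then $v,v'$ lie in the same crystal component, and so do $w,w'$. Let $\psi$ and $\phi$ be content-preserving isomorphisms from these two components onto components of barred and unbarred words, respectively. Then*
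$$\psi(v)\phi(w)\approx\phi(w')\psi(v').$$

*Proof.* Choose $N$ larger than the lengths of these words and the absolute values of their indices. Apply operators $\hat e_i$ with $-N\le i<N$ to both sides until none applies. We obtain $v_0w_0\approx w_0'v_0'$.

A left factor of a highest word is highest. Hence all indices of $v_0$ exceed $N-|v|>0$, and all indices of $w_0'$ are less than $-N+|w|<0$. An unbarred letter can only increase when it moves left, so the indices of $w_0$ are negative as well.

All exchanges between $v_0$ and $w_0$ are therefore plain transpositions. This gives $v_0'=v_0$ and $w_0'=w_0$, and also $\psi(v_0)\phi(w_0)\approx\phi(w_0)\psi(v_0)$. Now undo the raising operators. They commute with exchanges, with $\psi\otimes\phi$, and with $\phi\otimes\psi$. ∎

For a word $w$, take the $\approx$-equivalent word in which all barred letters come first. Interleave its barred and unbarred parts according to the original pattern of $w$, without changing any letter. Call the result $\upsilon(w)$. This defines a bijection $\upsilon$ on words over $\mathcal Z$. An exchange in $w$ becomes a plain transposition in $\upsilon(w)$.

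**Proposition 3.**

*(a) The words $w$ and $\upsilon(w)$ have the same strict ascents.*

*(b) If $w$ is positive, $\upsilon$ maps its symplectic plactic class onto the Knuth class of $\upsilon(w)$.*

*(c) Positive columns $C_1,\dots,C_r$ form a symplectic tableau if and only if cutting $\upsilon(C_r\cdots C_1)$ at the same places gives the columns of a semistandard tableau.*

*Proof.* Let $w=w_1tw_2$, where the factor $t$ is unbarred. To compute $\upsilon(w)$, first bring the barred letters of $w_2$ to the front of $w_2$. Then carry them through $t$. The remaining exchanges do not touch this factor.

Let $t'$ be the corresponding factor of $\upsilon(w)$. By Lemma 2, $t'$ lies in the component of $t$. Moreover, replacing $t$ by $\phi(t)$ in $w$ has the sole effect of replacing $t'$ by $\phi(t')$ in $\upsilon(w)$. The symmetric argument applies to barred factors.

(a) For two adjacent letters of the same kind, the component determines whether they form an ascent. For letters of different kinds, the pattern of bars determines it.

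(b) Extend (R1) and (R2) to $\mathcal Z$ by the same formulas. They preserve positivity, because in (R2) the index of $y$ is at most $i$.

On three letters of the same kind, the relation is the Knuth move. This move is an isomorphism between the two components of shape $(2,1)$, so it commutes with $\upsilon$ by the opening observation.

On three letters of mixed kinds, (R1) and (R2) together have the following description: perform one exchange, provided it interchanges the patterns (ascent, non-ascent) and (non-ascent, ascent). The mixed Knuth moves have the same description, with a plain transposition in place of the exchange. By (a), the two sets of moves correspond under $\upsilon$.

(c) We use a fact valid both in type $A$ and in type $C_N$ for large $N$. A product $C_r\cdots C_1$ of columns of heights $\pi_r',\dots,\pi_1'$ lies in a component of highest weight $\le\pi$, with equality exactly when the columns form a tableau.

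Let $T$ be a symplectic tableau of shape $\pi$. Let $U$ be the semistandard tableau in the Knuth class of $\upsilon(w(T))$, and let $\sigma$ be its shape. By (a), the word $\upsilon(w(T))$ is a product of columns of heights $\pi'_j$, so $\sigma\le\pi$. By (a) and (b), $w(T)$ is congruent to $\upsilon^{-1}(w(U))$, which is a product of positive columns of heights $\sigma'_j$. So $\pi\le\sigma$. Hence $\sigma=\pi$ and $\upsilon(w(T))=w(U)$.

Conversely, suppose $w$ is positive and $\upsilon(w)$ is the reading of a semistandard tableau. Apply the preceding argument to $T=P(w)$. A Knuth class contains only one tableau, so $w=w(T)$, with the same column heights. ∎

## 4. Two affine crystal structures

A *state* is a $g$-tuple $X=(C_1,\dots,C_g)$ of possibly empty columns over $\mathcal Z$. Its word is $w(X)=C_g\cdots C_1$. We regard a tableau as a state by appending empty columns.

By Lemma 1, a state extends uniquely to an *array* of finite sets $(A_{ij},B_{ij})_{i,j\in\mathbb Z}$ that is periodic under $(i,j)\mapsto(i+g,j+g)$, has $C_j=\bar A_{jj}B_{jj}$, and satisfies
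$$\bar A_{ij}\,B_{ij}\approx B_{i+1,j}\,\bar A_{i,j-1}.\tag{4}$$
Any one diagonal $i-j=t$ determines the array. The size of $A_{ij}$ depends only on $i$, and the size of $B_{ij}$ only on $j$.

Call $X$ *positive* if its columns are positive. Call it *bounded* if $B_{j+1,j}\cup A_{j,j-1}\subset(-\infty,n]$ for all $j$. By Lemma 1, a positive state is bounded exactly when all its columns are $n$-admissible.

Relation (4) gives
$$\bar A_{i,j+1}\,(B_{i,j+1}B_{ij})\approx(B_{i+1,j+1}B_{i+1,j})\,\bar A_{i,j-1}.$$
Fix $j$ modulo $g$. By Lemma 2 and §2.1, all pairs $(B_{ij},B_{i,j+1})$ have the same reduced signature $\sigma_j^+$. The displayed relations remain true if we apply the two-column operator $f$ to all these pairs. Recomputing the intermediate sets $A_{ij}$ by (4) then gives a new array. We denote its state by $f_j^+X$, and define $e_j^+$ likewise.

In the same way, the pairs $(\bar A_{ij},\bar A_{i+1,j})$, for fixed $i$ modulo $g$, have a common reduced signature $\sigma_i^-$. They define operators $e_i^-,f_i^-$.

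The operators $e_j^+,f_j^+$ leave $A_{ij'}$ unchanged for $j'\not\equiv j$, so they preserve every $\sigma_i^-$. Symmetrically, $e_i^-,f_i^-$ preserve every $\sigma_j^+$. The signature rule therefore gives two families of mutually inverse partial operators, indexed by $j\in\mathbb Z/g$:

- $e_j,f_j$, defined by the signature $\sigma_j^-\sigma_j^+$;
- $e'_j,f'_j$, defined by the signature $\sigma_j^+\sigma_j^-$.

In each case we apply the operator of superscript $-$ or $+$ according to the part in which the selected sign lies. Rotating the columns of a state cyclically shifts the subscripts of all these operators. A state is *highest* if $e_1,\dots,e_{g-1}$ kill it.

**Proposition 4.**

*(a) The operators $e_j,f_j$ send positive states to positive states of the same weight. For $j\ne0$ they preserve the plactic class of the word. A positive state is highest if and only if it is a symplectic tableau.*

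*(b) The operators $e_j',f_j'$ preserve boundedness.*

*(c) Let $T$ be a symplectic tableau with columns $C_1,\dots,C_r$, where $0<r<g$. Write $w(T)=yw'$ with $y$ a letter, and put $X'=(\emptyset,\dots,\emptyset,C_1,\dots,C_r)$. Then $f_0X'\neq0$ and $w(f_0X')=w'y$.*

*Proof.* (a) By (4),
$$w(X)\approx\bar A_{gg}\bar A_{g-1,g}\cdots\bar A_{1g}\;B_{1g}\cdots B_{11}.$$
So $\upsilon(w(X))$ is the word of the columns $\bar A_{jg}B_{1j}$, $1\le j\le g$.

Let $1\le j<g$. The operator $f_j^+$ does not change the sets $A_{ig}$, and $f_j^-$ does not change the sets $B_{1i}$. Barred letters precede unbarred letters, so $e_j,f_j$ act on these columns as the ordinary two-column operators. Proposition 3 now proves all the assertions for $j\ne0$. Rotation preserves positivity and weight, which gives the case $j=0$.

(b) Write $Y^*=\{n+1-y:y\in Y\}$. Applying $\iota$ to (4) shows that
$$A^\vee_{ji}=B^*_{i+1,j},\qquad B^\vee_{ji}=A^*_{i,j-1}$$
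is again an array. Its state $X^\vee$ is positive exactly when $X$ is bounded. Since $\iota$ is increasing on each kind of letter, the map $X\mapsto X^\vee$ interchanges the operators of superscripts $+$ and $-$. It therefore turns $e'_j,f'_j$ into $e_j,f_j$, and (a) applies.

(c) Rotate $X'$ one step, so that its first two columns are $C_r,\emptyset$. On a pair consisting of a column and an empty column, the ordinary operator $f$ moves the first letter and leaves the word unchanged. By the proof of (a), $f_1$ also leaves the word of the rotated state unchanged. It therefore moves $y$ into the empty column. Rotating back gives a state with word $w'y$. ∎

The two conditions that define a tableau of type $C_n$ are thus controlled by different crystal structures. The next section compares these structures.

## 5. Solitons

Let $\kappa=(\ell_1\le\dots\le\ell_s)$, $\xi\in\mathbf B(\kappa,\mu)$ and $p\in\mathbb Z^s$. Choose functions $\alpha_k,\beta_k:\mathbb Z\to\mathbb Z$ with
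$$\alpha_k(i)-\alpha_k(i-1)=a_k(i),\qquad\beta_k(j)-\beta_k(j-1)=b_k(j),\qquad\alpha_k(0)-\beta_k(0)=p_k .$$
Put $h_k(i,j)=\alpha_k(i)-\beta_k(j)$, which does not depend on the choice. We call $(\kappa,\xi,p)$ a *datum* if, whenever $\ell_k=\ell_{k+1}$,
$$h_k(i,j-1)\le h_{k+1}(i-1,j)\quad\text{for all }i,j.\tag{5}$$

We have $h_k(i,j)=\ell_k(i-j)/g+O(1)$. So for $i-j\gg0$, the inequality in (5) holds for every $k<s$, and all the $h_k(i,j)$ exceed $n$. For such $i,j$ set
$$A_{ij}=I_i\cup\bigcup_k\big(h_k(i-1,j),\,h_k(i,j)\big],\qquad B_{ij}=\bigcup_k\big(h_k(i-1,j),\,h_k(i-1,j-1)\big],\tag{6}$$
where $I_i=\{n+1-m: i\in c_m\}$.

When $B_{ij}$ parks on $A_{ij}$, the two $k$-th intervals together fill $\big(h_k(i-1,j),h_k(i,j-1)\big]$. These filled intervals are disjoint by (5). Lemma 1 therefore shows that (6) satisfies (4). Hence (6) extends uniquely to an array, whose state we denote by $\Psi(\kappa,\xi,p)$. The height of its $j$-th column is the number of letters $j$ in $\xi$.

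Let $f_j^\pm$ act on a datum by applying $f_j$ to $\xi^\pm$. If it acts on $a_k$, lower $\alpha_k$ by one on the residue class $j$. If it acts on $b_k$, lower $\beta_k$ in the same way. Thus $p$ changes only when $j=0$, and then
$$p_k\text{ changes by }[b_k]-[a_k].\tag{7}$$
Let $e_j^\pm$ be the inverse operations.

**Lemma 5.** *These operations preserve (5). The map $\Psi$ commutes with $e_j^\pm,f_j^\pm$, and $\sigma_j^\pm$ is the reduced $j$-signature of $\xi^\pm$.*

*Proof.* Put $\eta(\beta,\beta')=\max_j\big(\beta'(j)-\beta(j-1)\big)$. Condition (5) says
$$\eta(\alpha_{k+1},\alpha_k)+\eta(\beta_k,\beta_{k+1})\le0.$$

Let $t_j=\beta_{k+1}(j)-\beta_k(j-1)$, so that $t_j-t_{j+1}=b_k(j)-b_{k+1}(j+1)$. If $f_j$ acts on $b_k$, the signature rule gives $t_j>t_{j+1}$, and the operation raises $t_{j+1}$ by one. If $f_j$ acts on $b_{k+1}$, then $t_j\le t_{j+1}$, and the operation lowers $t_j$ by one. In both cases the maximum is unchanged. The same argument applies to $a_{k+1}\otimes a_k$. So both values of $\eta$ are invariant, and (5) is preserved.

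Now take $i-j\gg0$ and put $m_k=h_k(i-1,j)$. The $k$-th intervals of $B_{ij}$ and $B_{i,j+1}$ are, respectively,
$$(m_k,\ m_k+b_k(j)]\qquad\text{and}\qquad(m_k-b_k(j+1),\ m_k].$$
By (5), inside $(m_k,m_{k+1}]$ the set $B_{ij}$ is an initial segment of length $b_k(j)$, and $B_{i,j+1}$ is a final segment of length $b_{k+1}(j+1)$. An overlap of these segments only removes pairs $+-$ that would cancel anyway. So $(B_{ij},B_{i,j+1})$ has the same reduced signature as $b_1\otimes\cdots\otimes b_s$.

If $f_j$ selects $b_k$, the two-column operator moves the letter $m_k+1$. In (6), this is exactly the effect of lowering $\beta_k(j)$ by one. Neither operation changes the other sets $B$, or the sets $A_{ij'}$ with $j'\not\equiv j$. The remaining sets are determined by (4), so the two arrays agree.

For barred letters, put $m_k=h_k(i,j)$. The $k$-th intervals of $A_{ij}$ and $A_{i+1,j}$ are $(m_k-a_k(i),m_k]$ and $(m_k,m_k+a_k(i+1)]$. We now scan indices in decreasing order. The same argument gives the signature of $a_s\otimes\cdots\otimes a_1$. The indices $n,n-1,\dots,n-d+1$ then give the signature of $c_1\otimes\cdots\otimes c_d$. Moving $\overline{m_k}$ amounts to lowering $\alpha_k(i)$, and moving $\overline{n+1-m}$ amounts to applying $f_i$ to $c_m$.

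The assertions for $e_j^\pm$ follow by taking inverses. ∎

Consequently, $e_j,f_j$ act on data through $\xi^-\otimes\xi^+$, whereas $e'_j,f'_j$ act through $\xi^+\otimes\xi^-$. Both crystals are connected, so either family can bring $\xi$ to the top element $u$.

We next describe the states with $\xi=u$, for which $I_j=\{n+1-m:\mu_m\ge j\}$ when $1\le j\le g$. For a finite set $S$, obtain $\tilde S$ by subtracting $d$ from each element that is at most $n$. Then $\tilde S$ avoids $I_1=(n-d,n]$. Let $X_S$ be the state with columns
$$C_1=\overline{(\tilde S\cup I_1)}\ \tilde S,\qquad C_j=\bar I_j\quad(2\le j\le g).$$

**Lemma 6.** *The data with $\xi=u$ are exactly the triples $(\kappa,u,p(S))$ given by Fact 3, and $\Psi(\kappa,u,p(S))=X_S$. The state $X_S$ is positive if and only if $S\subset(d,\infty)$, and it then has weight $\mu$. It is bounded if and only if $\tau S\subset(-\infty,n]$.*

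*Proof.* For $\xi=u$, condition (5) is strongest at $i=j=1$. There it reads $p_k+\ell_k\le p_{k+1}-\ell_k$, which is the condition in Fact 3.

In the array of $X_S$, unbarred blocks are empty unless $j\equiv1$. They avoid $I_1$, so they cross the blocks $\bar I_i$ with $i\not\equiv1$ unchanged. At cells with $i\equiv j\equiv1$, parking performs one box–ball step on $\mathbb Z\setminus I_1$. Hence the diagonal $i-j=tg$ is the state $X_{\tau^tS}$. For large $t$ this agrees with (6), by Fact 3.

The remaining assertions follow directly from the definition of $X_S$ and Lemma 1. ∎

Define
$$G_k(\xi)=H(a_k\otimes\cdots\otimes a_1\otimes c_1\otimes\cdots\otimes c_d\otimes b_1\otimes\cdots\otimes b_{k-1};\ b_k),$$
$$G'_k(\xi)=H(b_k\otimes\cdots\otimes b_s\otimes a_s\otimes\cdots\otimes a_{k+1};\ a_k).$$

**Lemma 7.** *The number $p_k+G_k(\xi)$ is invariant under all $e_j,f_j$. The number $p_k-G'_k(\xi)$ is invariant under all $e'_j,f'_j$. If $\xi$ is highest, then*
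$$G_k(\xi)+G'_k(\xi)=E_{\ell_k}(\xi).$$

*Proof.* Since $R$ is the identity on $\mathbf B^{1,\ell_k}\otimes\mathbf B^{1,\ell_k}$, any row of length $\ell_k$ carried through $a_k$ emerges as $a_k$. The same holds for $b_k$.

By (2), $f_0$ therefore changes $G_k$ by $[a_k]-[b_k]$. Likewise $f'_0$ changes $G'_k$ by $[b_k]-[a_k]$. Comparing with (7) proves both invariance statements.

Now write $\xi=x\otimes a_k\otimes x'$. Carry a copy of $a_k$ leftwards through $a_k\otimes x'\otimes x$. It collects the energy $G'_k$ up to and including $b_k$. It emerges there as $b_k$ and then collects $G_k$. Thus
$$G_k+G_k'=H(a_k\otimes x'\otimes x;\ a_k).$$
If $\xi$ is highest, so is $x\otimes a_k$. Hence $a_k$ emerges from $x$ as $1^{\ell_k}$, and
$$G_k+G'_k=H(x;a_k)+H(a_k\otimes x';1^{\ell_k}).$$

On the other hand, carry $1^{\ell_k}$ through $\xi$. It collects $H(a_k\otimes x';1^{\ell_k})$, emerges as $a_k$, and then collects $H(x;a_k)$. The total is $E_{\ell_k}(\xi)$. ∎

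**Proposition 8.** *There is an injection $(S,\xi)\mapsto X(S,\xi)$ into the set of states, defined for every finite $S\subset\mathbb Z$ and every $\xi\in\mathbf B(\kappa,\mu)$, where $\kappa$ lists the soliton lengths of $S$. It is given by*
$$X(S,\xi)=\Psi(\kappa,\xi,p),\qquad p_k=p_k(S)-G_k(\xi).\tag{8}$$
*If $J_k$ are the riggings of $S$, the following hold.*

*(a) The operators $e_j,f_j$ fix $S$ and act on $\xi$.*

*(b) The state $X(S,\xi)$ is positive if and only if $J_k\ge d$ for all $k$. It then has weight $\mu$.*

*(c) If $\xi$ is highest, $X(S,\xi)$ is bounded if and only if $J_k\le n+E_{\ell_k}(\xi)-2Q_{\ell_k}(\kappa)$ for all $k$.*

*Proof.* Start from the datum $(\kappa,u,p(S))$ and follow a path of operators $e_j,f_j$ from $u$ to $\xi$. Since $G_k(u)=0$, Lemma 7 shows that we arrive at the triple in (8). So this triple is a datum, and (a) follows from Lemmas 5 and 7.

Suppose $X(S,\xi)=X(S',\xi')$. By (a), we may apply the same operators to both sides and assume $\xi=u$. Comparing column heights shows that $\xi'$ has the weight of the top element of its crystal, so it is that element. Then $X_S=X_{S'}$, and hence $S=S'$. This proves injectivity.

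By Proposition 4(a), $X(S,\xi)$ is positive exactly when $X_S$ is. Lemma 6 and Fact 3 now give (b).

For (c), bring $\xi$ to the top using the operators $e'_j,f'_j$ instead. We reach a state $X_{S'}$, where $S'$ has the same soliton lengths as $S$. By Lemma 7,
$$p_k(S')=p_k-G'_k(\xi)=p_k(S)-E_{\ell_k}(\xi).$$
So the riggings of $S'$ are $J_k-E_{\ell_k}(\xi)$. By Proposition 4(b), $X(S,\xi)$ is bounded exactly when $X_{S'}$ is. Lemma 6 and Fact 3 finish the proof. ∎

## 6. The number of cyclages is the energy

**Proposition 9.** *Let $S\subset(d,\infty)$, and let $\xi$ be highest, with fewer than $g$ letters in total. Then $T=X(S,\xi)$ is a symplectic tableau of weight $\mu$, and*
$$S(T)=S,\qquad\mathrm{cyc}(T)=D(\xi).$$

*Proof.* Propositions 4(a) and 8 show that $T$ is a symplectic tableau of weight $\mu$. Let $r<g$ be its number of nonempty columns. All letters of $\xi$ lie in $[1,r]$. We examine the three possible steps of Lecouvey's algorithm.

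*Cycling.* Suppose $r>\max(\mu_1,1)$. The state $X'$ of Proposition 4(c) has the same word as $T$. By Proposition 4(a), raising it with $e_1,\dots,e_{g-1}$ leads to $T$. Thus $X'=X(S,\zeta)$ for some $\zeta$ with $D(\zeta)=D(\xi)$.

Since $X'$ is a rotation of $T$, the letters of $\zeta$ lie in $(g-r,g]$, and $e_j\zeta=0$ for $g-r<j<g$. Both properties survive any reordering of the factors by $R$, and both pass to the first factor.

A factor carried to the front is therefore either a row consisting of letters $g-r+1$, or a column $\{g-r+1,\dots,g-r+\mu_m\}$. Because $r>\max(\mu_1,1)$, it contains no letter $g$, so $f_0$ cannot act on it. Formula (3) gives $D(f_0\zeta)=D(\xi)-1$.

By Proposition 4(a) and (c), the next tableau in the algorithm is obtained by raising $f_0X'$ to a highest state. It is therefore $X(S,\xi_1)$, where $\xi_1$ is highest and $D(\xi_1)=D(\xi)-1$.

*Reduction.* Suppose $r=\mu_1>0$. Then $c_1=\{1,\dots,r\}$. Every nonempty column of $T$ contains $\bar n$, and no column contains $n$.

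By Lemma 1 and induction on $i-j\ge0$, every nonempty $A_{ij}$ contains $n$ and no $B_{ij}$ does. In each parking operation, either $A_{ij}$ is empty and nothing moves, or the place $n$ is occupied from the start. So deleting this place and raising all smaller indices by one commutes with (4).

Formula (6) now shows that the reduced tableau is $\Psi(\kappa,\xi^\flat,p)$ for the weight $(\mu_2,\mu_3,\dots)$. Here $p$ is as in (8), and $\xi^\flat$ is $\xi$ with the factor $c_1$ removed. The element $\xi^\flat$ is highest, because $c_1$ has empty $j$-signature for $1\le j<r$ and no letter exceeds $r$.

Let $v$ be any row or column with letters in $[1,r]$. The operators $e_1,\dots,e_{r-1}$ bring $v\otimes c_1$ and $c_1\otimes v$ to the top while acting only on $v$. Hence $R$ simply transposes $v$ and $c_1$, and the local energy is zero in either order.

It follows that $G_k(\xi^\flat)=G_k(\xi)$ and $D(\xi^\flat)=D(\xi)$. So the reduced tableau is $X(S,\xi^\flat)$, with the same set $S$ and the same energy.

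*Stopping.* If $\mu=0$ and $r\le1$, then $\xi=u$. In this case $T$ is the column $\bar SS$ and $D(\xi)=0$.

Each step thus preserves $S$. A cyclage lowers $D$ by one, a reduction preserves $D$, and the final value of $D$ is zero. ∎

## 7. Proof of Theorems A and B

Let $\mathcal P$ be the set of pairs $(S,\xi)$ described in Theorem B. By Propositions 4(a) and 8, the map $(S,\xi)\mapsto X(S,\xi)$ is an injection
$$\mathcal P\hookrightarrow\mathrm{Tab}_n(\lambda,\mu).\tag{9}$$

Given $(S,\xi)\in\mathcal P$, let $(\nu^a)_{a\ge1}$ be the labelled partitions attached to $\xi$ by Fact 1. Give the part $\ell_k$ of $\nu^0=\kappa$ the label
$$n+Q_{\ell_k}(\nu^1)-2Q_{\ell_k}(\kappa)-J_k.\tag{10}$$
Since $E_\ell(\xi)=Q_\ell(\nu^1)$, the inequalities defining $\mathcal P$ say exactly that this label lies in $[0,V^0_{\ell_k}]$. By Facts 1 and 3, we obtain a bijection $\mathcal P\to\mathrm{RC}_n(\lambda,\mu)$.

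Fact 2 at $q=1$, together with (1), gives $|\mathcal P|=|\mathrm{Tab}_n(\lambda,\mu)|$. Hence (9) is a bijection. Proposition 9 identifies $S(T)$ and $\mathrm{cyc}(T)$, so it remains to compare charge with cocharge.

Let $\mathcal E(S)=\{i\in S:i+1\notin S\}$ be the set of right ends of the maximal intervals of $S$. The parking rule gives
$$i\in\mathcal E(S)\iff i\notin\tau S\ \text{ and }\ i+1\in\tau S .$$
Thus the maximal intervals of $\tau S$ begin immediately after those of $S$ end. So $\tau$ preserves the size of $\mathcal E(S)$ and increases the sum of its elements by $|S|=|\kappa|$.

For large $t$, Fact 3 gives $\mathcal E(\tau^tS)=\{p_k(S)+t\ell_k:1\le k\le s\}$. Therefore
$$|\mathcal E(S)|=s,\qquad\sum_{i\in\mathcal E(S)}i=\sum_kp_k(S)=\sum_kJ_k+\langle\kappa,\kappa\rangle .$$
Summing (10) over $k$ gives $\sum_k(n-J_k)=L^0+2\langle\kappa,\kappa\rangle-\langle\kappa,\nu^1\rangle$. Hence
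$$\sum_{i\in\mathcal E(S)}(n-i)=\langle\kappa,\kappa\rangle-\langle\kappa,\nu^1\rangle+L^0 .$$

For $T=X(S,\xi)$, Proposition 9 and Fact 1 now yield
$$\mathrm{ch}_n(T)=cc_A+2\big(\langle\kappa,\kappa\rangle-\langle\kappa,\nu^1\rangle+L^0\big)=cc .$$
This proves Theorem B. Summing over $T$ and applying Fact 2 proves Theorem A. ∎

Theorem B also enumerates each of Lecouvey's cyclage trees in weight zero, by shape and by distance to the root.

**Corollary.** *Let $S\subset[1,\infty)$ be finite, with soliton lengths $\kappa$. Summing over the symplectic tableaux of shape $\lambda$ and weight zero whose cyclage ends at $\bar SS$, we have*
$$\sum_Tq^{\mathrm{cyc}(T)}=\widetilde K^{A}_{\lambda',\,\kappa\cup\kappa}(q),$$
*the cocharge Kostka–Foulkes polynomial of type $A$.*

*Proof.* In weight zero the algorithm does not depend on $n$. For large $n$, the upper bounds in Theorem B hold for every $\xi$. The sum is therefore $\sum q^{D(\xi)}$ over the highest elements of weight $\lambda'$ in a product of rows of lengths $\kappa\cup\kappa$. By [NY], this is the stated polynomial. ∎

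**Example.** Take $n=2$, $\lambda=(3,3)$ and $\mu=0$, so that $K_{\lambda\mu}(q)=q^4+q^6$. One rigged configuration has $\kappa=(1,2)$, $\nu^1=(2,2)$ and $\nu^2=(2)$, with all labels zero. It has $cc_A=6$, $cc=4$ and $J=(0,0)$, which corresponds to $S=\{1,3,4\}$.

Theorem B predicts a tableau that reaches this column after six cyclages. Listing tableaux by their columns, direct insertion gives
$$(\bar2\bar1,\ \bar11,\ 12)\to(\bar2\bar11,\ \bar11,\ 2)\to(\bar2\bar112,\ \bar11)\to(\bar3\bar2\bar12,\ 13)$$
$$\to(\bar4\bar3\bar11,\ 34)\to(\bar4\bar3\bar113,\ 4)\to(\bar4\bar3\bar1134).$$
The charge of the first tableau is $6+2(2-1)+2(2-4)=4$, as predicted.
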